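\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\ve}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Continuous coefficients and unrectifiable boundaries]
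{Green functions for continuous coefficients and domains with purely
unrectifiable boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that continuity of the coefficients is not enough for the
one-phase free boundary problem for elliptic measure. In each dimension
$n\ge2$ we build a purely unrectifiable Ahlfors regular set $E$ of dimension
$n-1$, and an operator $-\dv A\nabla$ with uniformly continuous coefficients,
as close to the Laplacian as we wish, that has a Green function at infinity
comparable to the distance to $E$. In addition,
\begin{enumerate}
\item the elliptic measure is doubling and satisfies the reverse H\"older
inequality with exponent $\infty$;
\item $A$ equals the identity on $E$ and can be given any modulus of
continuity that fails the square Dini condition; for $n\ge3$ this range is
optimal;
\item the complement of $E$ is semi-uniform, so this condition cannot replace
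Harnack chains in the known results for continuous coefficients.
\end{enumerate}
A compactness argument shows that every such set is flat at most small
scales.
\end{abstract}

\maketitle

\noindent{\bf Key words:} Green function, elliptic measure, rectifiability,
continuous coefficients.

\tableofcontents

\section{Introduction}

Let $L=-\dv A\nabla$ be an elliptic operator on a domain
$\Omega\subset\R^n$. The one-phase free boundary problem asks whether the
elliptic measure of $L$ can be absolutely continuous with respect to
$\cH^{n-1}$ on a set of finite measure without being rectifiable. Our purpose
is to show that it can, even when $A$ is uniformly continuous and
$\partial\Omega$ is Ahlfors regular, and to find how much continuity is
compatible with this behavior.

The theorems that exclude it come in two families. Those of the first family
need no connectedness, but they need a rate for the regularity of $A$. The
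Laplacian was treated in \cite{AHM} and, quantitatively, in \cite{HLMN}.
Prat, Puliatti and Tolsa \cite{PPT} allowed H\"older coefficients, and Merlo,
Mourgoglou and Puliatti \cite{MMP} allowed Dini-type conditions on the mean
oscillation. Quantitative results under Carleson conditions on $A$ are in
\cite{AGMT,CHM}. See \cite{To} for a recent survey.

The theorems of the second family come from compactness. They need no rate,
but they assume that $\Omega$ is uniform, i.e., has corkscrew points and
Harnack chains. Toro and Zhao \cite{TZ} obtained rectifiability for continuous
coefficients, and Azzam and Mourgoglou \cite{AM} for coefficients of vanishing
mean oscillation. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ}
deduced uniform rectifiability from the $A_\infty$ property when the
oscillation of $A$ on Whitney balls is small.

Some regularity is certainly needed: David and Mayboroda \cite{DM2} found an
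operator whose elliptic measure on the four corner Cantor set is comparable to
$\cH^1$. Their domain is uniform, so by \cite{TZ} such an example cannot be
continuous. As far as we know, it has remained open whether continuity alone
suffices once the Harnack chains are removed. We shall see that it does not.
The statement requires a few definitions.

Throughout, $E\subset\R^n$ is closed, $\Omega=\R^n\sm E$,
$\delta(X)=\dist(X,E)$, and $\sigma=\cH^{n-1}_{|E}$. We write $\omega^X$ for
the elliptic measure of $L$ with pole at $X$. The set $E$ is Ahlfors regular
when $\sigma(B(x,r))\approx r^{n-1}$ for all $x\in E$ and $r>0$. It is purely
unrectifiable when it meets each Lipschitz image of $\R^{n-1}$ in a
$\sigma$-null set. We say that $\Omega$ has corkscrew points when each ball
$B(x,r)$ centered on $E$ contains a point where $\delta\ge cr$.

\begin{definition}\label{dsu}
A path from $X$ to $Y$ is a \emph{cigar} for $E$, with constant $C$, if its
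length is at most $C|X-Y|$ and, at each of its points, $C\delta$ is at least
the length of the path from that point to the nearer end. Following
\cite{AH}, we call $\Omega$ \emph{semi-uniform} if every $X\in\Omega$ is
joined to every $y\in E$ by a cigar with a fixed constant.
\end{definition}

For the Laplacian, semi-uniformity is exactly the connectedness that the
$A_\infty$ property requires \cite{Az}.

A \emph{modulus} is a continuous, concave, nondecreasing function
$\theta:[0,\infty)\to[0,\infty)$ with $\theta(0)=0$. We often use the fact
that $\lambda\theta(t)\le\theta(\lambda t)$ for $0\le\lambda\le1$. Our moduli
will fail the square Dini condition, that is,
\begin{equation}\label{nd}
\int_0^1\theta(t)^2\,\frac{dt}t=+\infty .
\end{equation}
Here is the main result.

\begin{theorem}\label{tmain}
Let $n\ge2$, and let $\theta$ be a modulus that satisfies \eqref{nd}. There
are an Ahlfors regular set $E\subset\R^n$ and a symmetric matrix $A$ on
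$\R^n$, with $\frac12I\le A\le2I$, that have the following properties. All the
constants depend only on $n$.
\begin{enumerate}
\item[(a)] $E$ is purely unrectifiable. The set $\Omega$ is connected,
semi-uniform, and has corkscrew points.
\item[(b)] $|A(X)-A(Y)|\le\theta(|X-Y|)$ on $\R^n$. Moreover $A=I$ on $E$ and
where $\delta\ge1$, $A$ is smooth in $\Omega$, and
$|A-I|+\delta|\nabla A|\le\theta(\delta)$ in $\Omega$.
\item[(c)] There is a Lipschitz function $G$ such that $LG=0$ in $\Omega$ and
\begin{equation}\label{Gd}
C^{-1}\delta\le G\le C\delta .
\end{equation}
\item[(d)] Each $\omega^X$ is mutually absolutely continuous with $\sigma$.
If $y\in E$, $X\in\Omega\sm B(y,20r)$, and $F\subset E\cap B(y,2r)$ is a Borel
set, then
\begin{equation}\label{RH}
\omega^X(F)\le C\,\frac{\sigma(F)}{r^{n-1}}\;\omega^X(B(y,r)).
\end{equation}
\end{enumerate}
\end{theorem}

Since $\min(\theta,\ve)$ still satisfies \eqref{nd}, we can make
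$\|A-I\|_\infty$ as small as we like without changing the constants. Thus the
theorems of the second family have no analogue in unbounded semi-uniform
domains, and those of the first family do not extend to continuous
coefficients. With $\theta(t)=(\log1/t)^{-1/2}$ near $0$, the measure
$(\delta|\nabla A|)^q\delta^{-1}dX$ is a Carleson measure for every $q>2$,
while $q=2$ is the Dahlberg--Kenig--Pipher condition. Our matrices are not
scalar, unlike the one in \cite{DM2}, and we do not address the scalar case.

\begin{remark}\label{rsharp}
For $n\ge3$, condition \eqref{nd} is necessary. Cao, Hidalgo-Palencia and
Martell \cite{CHM} proved the following for open sets with corkscrew points
and an Ahlfors regular boundary. If the elliptic measure is in
weak-$A_\infty$ and $\sup_{B(X,\delta(X)/2)}|A-I|^2\,\delta(X)^{-1}dX$ is a
Carleson measure, then the boundary is uniformly rectifiable. When the
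integral in \eqref{nd} converges, (b) gives this Carleson condition, and (d)
always gives weak-$A_\infty$. The same threshold governs the direct problem in
a half space \cite{CFK,FJK}.
\end{remark}

Our second theorem follows the method of David and Mayboroda in \cite{DM1}. They study the
boundary through a Green function with pole at infinity, i.e., a positive
solution that vanishes on $E$. They compare it, one ball at a time, with a
multiple of the distance, and they reduce to constant coefficients by taking
limits of domains and operators. Without Harnack chains this method still says
something. Denote by $\cB(\ve)$ the set of pairs $(y,t)\in E\times(0,\infty)$
for which there is no hyperplane $P$ such that $E\cap B(y,t)$ lies within
$\ve t$ of $P$ and $P\cap B(y,t)$ lies within $\ve t$ of $E$.

\begin{theorem}\label{tflat}
Let $n\ge3$, let $E\subset\R^n$ be Ahlfors regular, and let $A$ be symmetric,
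elliptic and uniformly continuous. Assume that some solution $G$ in $\Omega$
satisfies \eqref{Gd}. Then for each $\ve\in(0,1)$ there is a constant $C_\ve$
with the following property. For each $T>1$ there is $r_T>0$ such that
\begin{equation}\label{window}
\int_{E\cap B(x,r)}\int_{r/T}^r{\bf 1}_{\cB(\ve)}(y,t)\,
\frac{dt\,d\sigma(y)}t\le C_\ve\,r^{n-1}
\quad\text{for $x\in E$, $r\le r_T$.}
\end{equation}
\end{theorem}

Uniform rectifiability is the same estimate with $T=\infty$ and all $r$
\cite{DS}. So a counterexample has to be flat over longer and longer ranges of
scales, and break up only in between. In the flat ranges one expects, as in
\cite{DM1}, that $G$ is close to a multiple of the distance to a plane on each
side. But nothing prevents the multiple from drifting. This slope is also the
controlled quantity of our induction, in the plane, which has three ingredients.

The first is an arc $\Gamma$ that ends in two logarithmic spirals of angle
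$\pi/4$. Its harmonic Green function is comparable to the distance, even at
the endpoints (Section \ref{S3}). The second is a deformation that divides the
slope along $\Gamma$ by a prescribed factor, at the price of a very small
change of coefficients spread over many scales (Section \ref{S4}). Condition
\eqref{nd} is used only there. The third is to replace a curve by a row of
tiny copies of $\Gamma$. This destroys flatness and increases the slope by a
bounded factor, which the next deformation removes (Section \ref{S5}). We
finish the proof of Theorem \ref{tmain} in Section \ref{S6}, and prove Theorem
\ref{tflat} in Section \ref{S7}.

Several ideas come from elsewhere. Quasiconformal maps were used to produce
continuous coefficients in \cite{CFK}. The oscillation that increases length
at the second order is in the spirit of Nash \cite{Na}. Correcting the density
of a Cantor set generation after generation is the principle of \cite{DJJ};
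see also \cite{CJT}. Section \ref{S6} adapts arguments from
\cite{ACS,Ai,AH,DeS}.

\section{Basic estimates}\label{S2}

All matrices are symmetric and uniformly elliptic. In the construction their
eigenvalues lie in $[1/2,2]$. We use the local theory of \cite{HKM}, and in
particular the following three facts.

A nonnegative continuous function that is a solution where it is positive is a
subsolution. Next, let $u\ge0$ be a continuous subsolution in $B(X,2r)$.
Assume that it vanishes on a subset of $B(X,r)$ that is either a ball of
radius $\eta r$ or, if $n=2$, a continuum of diameter $\eta r$. Then
\begin{equation}\label{decay}
\sup_{B(X,r)}u\le\tau\sup_{B(X,2r)}u,
\end{equation}
where $\tau<1$ depends only on $n$, $\eta$ and the ellipticity. Finally,
bounded subsolutions on $\R^2$ are constant. Hence the maximum principle holds
for bounded solutions in any open set strictly contained in $\R^2$.

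We identify $\R^2$ with $\C$. If $f$ is an orientation preserving bilipschitz
map and $u$ is harmonic, then $u\circ f^{-1}$ is a solution for the matrix
\begin{equation}\label{Af}
A_f=\frac{Df\,Df^{T}}{\det Df}\circ f^{-1}.
\end{equation}
This matrix is a smooth function of $Df$, equal to $I$ when $\dbar f=0$.

Now let $n\ge3$ and let $E$ be Ahlfors regular. Denote by $G^X$ the Green
function with pole at $X$, extended by $0$ on $E$. It is symmetric, and
$G^X(Y)\le C|X-Y|^{2-n}$. For $y\in E$ and $r>0$ we have the standard bounds
\begin{align}
\omega^X(B(y,r))&\ge c &&\text{for }X\in\Omega\cap B(y,cr),\label{bour}\\
\omega^X(B(y,r))&\le Cr^{n-2}\sup_{B(y,4r)}G^X
 &&\text{for }X\notin B(y,5r),\label{cacc}\\
r^{n-2}\sup_{B(y,r)}G^X&\le C\omega^X(B(y,Cr))
 &&\text{for }X\notin B(y,Cr).\label{cfms}
\end{align}
None of them requires Harnack chains; see \cite[Section 2]{AGMT}.

\section{An arc whose Green function is comparable to the distance}\label{S3}

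In this section and the next one we write $z=x+iy$ and $\xi=x-y$. The
functions $\xi$ and $|\sin y|$ are well defined on the cylinder
$Z=\C/\pi(1+i)\Z$, for which $\{|y|\le\pi/2\}$ is a fundamental domain. The
map
\[
T(z)=\kappa\tanh\frac{(1+i)z}2
\]
is a conformal bijection from $Z$ to the Riemann sphere minus $\pm\kappa$. Its
pole is $z_\infty=\pi(1+i)/2$, where $\xi=0$ and $|\sin y|=1$. Let
$W\subset Z$ be the set where $|\xi|\ge1$ or $|y|\le1$. It stays away from
$z_\infty$, so we can fix $\kappa>0$ so small that $T(W)\subset B(0,1/5)$. Set
\[
\Gamma=T(\R)\cup\{\pm\kappa\},\qquad d(w)=\dist(w,\Gamma).
\]
Then $T$ maps the strip $\{0<y<\pi\}$ onto the complement of $\Gamma$ in the
sphere. We have $|T'|=\sqrt2\,\kappa\,(\cosh\xi+\cos(x+y))^{-1}$. Therefore,
when $|T(z)|\le2$,
\begin{equation}\label{Tprime}
|T'(z)|\approx e^{-|\xi|},\qquad |T''(z)|\le Ce^{-|\xi|},\qquad
d(T(z))\approx e^{-|\xi|}|\sin y|.
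\end{equation}
In the last estimate, the lower bound is Koebe's theorem. For the upper bound,
integrate $|T'|$ on the vertical segment from $z$ to the nearest side of the
strip.

\begin{lemma}\label{lspiral}
{\rm(i)} $\Gamma$ is the image of a segment by a bilipschitz homeomorphism of
$\C$.

{\rm(ii)} Let $\rho\ge4$, and let $u\ge0$ be continuous on $\ol B(0,\rho)$,
harmonic off $\Gamma$, and zero on $\Gamma$. Then, with absolute constants,
\[
u\approx u(1)\,d\ \text{ on }\ol B(0,1),
\qquad u(1)\ge\frac c{\log\rho}\,\min_{|w|=\rho}u .
\]
\end{lemma}

\begin{proof}
Use the coordinate $\zeta=(1+i)z\in\C/2\pi i\Z$. The segment
$(-\kappa,\kappa)$ corresponds to the line $\im\zeta=0$, and $T(\R)$ to the
line $\im\zeta=\re\zeta$. The shear $\zeta\mapsto\zeta+i\re\zeta$ maps the
first line to the second one. It preserves $\xi=\re\zeta$, and the spherical
derivative of $T$ is comparable to $e^{-|\xi|}$. So the shear induces a
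bilipschitz map of the sphere. This map fixes $\infty$, hence it is
bilipschitz on $\C$, and (i) follows.

The Green function of the strip with pole at $z_\infty$ is
\[
\frac12\log\Big(1+\frac{4e^{\pi/2}e^x\sin y}{|e^z-ie^{\pi/2}|^2}\Big),
\]
which is comparable to $e^{-|x|}\sin y$ away from the pole. Its transfer
$g_\Gamma$ by $T$ is the Green function of $\C\sm\Gamma$ with pole at
$\infty$. By \eqref{Tprime}, $g_\Gamma\approx d$ on $\ol B(0,2)$. Also
$g_\Gamma(w)\approx\log|w|$ for $|w|\ge2$. By Harnack's inequality,
$u\approx u(1)$ on the unit circle. Both statements in (ii) now follow by
comparing $u$ with multiples of $g_\Gamma$, in $B(0,1)\sm\Gamma$ and in
$B(0,\rho)\sm\Gamma$ respectively.
\end{proof}

\section{Changing the slope with small coefficients}\label{S4}

We now stretch a neighborhood of $\Gamma$ by a given factor $s$, with a map
that is almost conformal. It is essential that the constant $C_1$ below does
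not depend on $M$.

\begin{proposition}\label{pdef}
There is an absolute constant $C_1$, and for each $M\ge2$ there are constants
$\ve_M>0$ and $C_M$, such that the following holds. Let $1\le s\le M$, and let
$\theta\le\ve_M$ be a modulus that satisfies \eqref{nd}. Then there is a
$C_M$-bilipschitz homeomorphism $f$ of $\C$, smooth except at $\pm\kappa$,
such that
\begin{enumerate}
\item[(i)] $f(w)=w$ for $|w|\ge1/4$;
\item[(ii)] $|A_f-I|+d_f|\nabla A_f|\le C_M\theta(d_f)\le1/2$ off $f(\Gamma)$,
where $d_f=\dist(\cdot,f(\Gamma))$;
\item[(iii)] for some $\rho>0$ and all $w\in\Gamma$, $f$ multiplies the
distances in $B(w,\rho)$ by a factor between $s/C_1$ and $C_1s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\ve=\ve_M$. We shall choose a large number $\Lambda\ge4$, and then
$\ve$, in terms of $M$. The constants in $C_M$ and $O(\cdot)$ depend on $M$,
but not on $\Lambda$, $\ve$ or $\theta$. The constants in $\approx$ are
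absolute.

We take $f=T\circ h\circ T^{-1}$, where $h$ is a diffeomorphism of $Z$, equal
to the identity off $W$, such that
\begin{equation}\label{adm}
\begin{gathered}
|h(z)-z|+|Dh|+|(Dh)^{-1}|+|\sin y|\,|D^2h|\le C_M,\\
|\dbar h|+|\sin y|\,|\nabla\dbar h|\le C_M\,\theta(e^{-|\xi|}|\sin y|).
\end{gathered}
\end{equation}
It will be the composition of two maps. The first one dilates small
neighborhoods of the endpoints, and the second one lengthens the rest of the
arc.

\smallskip\noindent{\bf Part I: sliding along the arc.}
Set $q=\sqrt{\log s}$ and
\[
b_0(t)=\Big(q-\int_2^{\max(|t|,2)}\theta(e^{-u})\,du\Big)_+ .
\]
This function has compact support, by \eqref{nd} and because $\theta\le1$. Let
$b$ be its convolution with an even, nonnegative bump of integral $1$
supported in $[-1,1]$. Then $0\le b\le q$, $b=q$ on $[-1,1]$, and $b$ is
supported in some interval $[-t_0,t_0]$. Set
$S(t)=-\sgn(t)(q^2-b(t)^2)$. This is a smooth function that vanishes on
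$[-1,1]$, and
\begin{equation}\label{bS}
|b^{(j)}(t)|+|S^{(j)}(t)|\le C_M\,\theta(e^{-|t|})\le C_M\ve
\quad\text{for }j=1,2,3.
\end{equation}
In particular $|t+S(t)|=|t|-|S(t)|$ if $\ve$ is small. Define
\[
\Sigma(z)=z+S(\xi)+\tfrac{1+i}2\,\sin(2y)\,S'(\xi).
\]
Since $D\Sigma=I+O(\ve)$, this is a diffeomorphism of $Z$. It is the identity
where $|\xi|\le1$, it changes $\xi$ to $\xi+S(\xi)$, and it changes $|\sin y|$
by a factor $1+O(\ve)$. A computation gives
\[
\dbar\Sigma=(1-i)\sin^2(y)\,S'(\xi)+\tfrac12\sin(2y)\,S''(\xi).
\]
By \eqref{bS} and the concavity of $\theta$, $\Sigma$ satisfies \eqref{adm}.

\smallskip\noindent{\bf Part II: corrugations.}
We need a holomorphic substitute for $b$. Let
$a(z)=\pi^{-1/2}\int_\R b(t)e^{-(z-t)^2}dt$. This entire function is real on
$\R$, where $a=b+O(\ve)$. For $|y|\le1$, the function $a$ and its first two
derivatives are $O(e^{-(|x|-t_0)_+})$. Set
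\[
\lambda_j=\Lambda^j,\qquad \ve_j=\theta(e^{-t_0}/\lambda_j)\qquad(j\ge1).
\]
The $\ve_j$ are nonincreasing, and $\sum\ve_j^2=\infty$ by \eqref{nd}. Let $J$
be the first index such that $\sum_{j\le J}\ve_j^2\ge4$. Fix a smooth cutoff
$\chi$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. For
$1\le j\le J$ and $|y|\le\pi/2$, set
\[
g_j(z)=z+\frac{\chi(\lambda_jy)}{\lambda_j}
\Big(i\ve_ja(z)\sin(\lambda_jz)-\frac{\ve_j^2a(z)^2}8\sin(2\lambda_jz)\Big).
\]
Then
\begin{equation}\label{gj}
\lambda_j|g_j(z)-z|+|Dg_j-I|+\lambda_j^{-1}|D^2g_j|
\le C_M\,\ve_j\,e^{-(|x|-t_0)_+}.
\end{equation}
So $g_j$ is a diffeomorphism of the strip $\{|y|\le1/\lambda_j\}$, it is the
identity outside, and it is holomorphic for $|y|\le1/(2\lambda_j)$.

For real $\alpha$ and $t$,
\[
\Big|1+i\alpha\cos t-\frac{\alpha^2}4\cos2t\Big|^2
=1+\frac{\alpha^2}2+\frac{\alpha^4}{16}\cos^22t .
\]
We apply this with $\alpha=\ve_ja(x)$ and $t=\lambda_jx$ to compute
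$|g_j'(x)|$; the terms that contain $a'$ are $O(\ve_j/\lambda_j)$. Then we use
the bound on $D^2g_j$ to leave the real axis. For $|y|\le1/(2\lambda_j)$ this
gives
\begin{equation}\label{gain1}
\log|g_j'(z)|=\tfrac14\ve_j^2a(x)^2
+O\big(\ve_j^4+\ve_j/\lambda_j+\ve_j\lambda_j|y|\big).
\end{equation}

For $1\le m\le J$ let $H_m=g_1\circ\dots\circ g_{m-1}$, with $H_1$ the
identity. Let $|y|\le2/\lambda_m$. For $j<m$, denote by
$z_j=g_{j+1}\circ\dots\circ g_{m-1}(z)$ the point at which $g_j$ is evaluated.
It lies in the strip $\{|y|\le2/\lambda_{j+1}\}$, where $g_j$ is holomorphic.
So $H_m$ is holomorphic for $|y|\le2/\lambda_m$. By \eqref{gj},
$|z_j-z|\le C_M\ve_j/\lambda_{j+1}$, and so
\[
\lambda_j|\im z_j|\le C_M\ve_j/\Lambda+2\lambda_j/\lambda_m .
\]
We sum \eqref{gain1} at the points $z_j$. Since $\ve_j\le\ve$ and
$\sum_{j\le J}\ve_j^2\le5$, we obtain
\begin{equation}\label{gain2}
\log|H_m'(z)|=\tfrac14a(x)^2\sum_{j<m}\ve_j^2+O(\ve+\Lambda^{-1})
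\qquad\text{for }|y|\le2/\lambda_m .
\end{equation}
Fix $\Lambda$, and take $\ve$ small, so that this error is at most $1$. Then
$C_M^{-1}\le|H_m'|\le C_M$. By Cauchy's estimate, $|H_m''|\le C_M\lambda_m$
for $|y|\le1/\lambda_m$.

Set $g=g_1\circ\dots\circ g_J$. This is a diffeomorphism of $Z$, equal to the
identity for $|y|>1/\lambda_1$, and $g(z)=z+O(\ve)$. If $|y|\le1/\lambda_1$,
let $m\le J$ be the largest index such that $|y|\le1/\lambda_m$. Then
$g=H_m\circ g_m$ near $z$, and the first line of \eqref{adm} holds for $g$.
Moreover $\dbar g=(H_m'\circ g_m)\,\dbar g_m$ vanishes for
$|y|\le1/(2\lambda_m)$. In the remaining band, \eqref{gj} and the concavity of
$\theta$ give
\[
|\dbar g|+|y|\,|\nabla\dbar g|\le C_M\ve_me^{-(|x|-t_0)_+}
\le C_M\theta(e^{-|x|}/\lambda_m)\le C_M\theta(e^{-|x|}|y|).
\]
So $g$ satisfies \eqref{adm}. Finally,
$\frac14\sum_{j<J}\ve_j^2=1+O(\ve^2)$, and \eqref{gain2} shows that for all
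vectors $v$,
\begin{equation}\label{gain3}
|Dg(z)v|\approx e^{a(x)^2}|v|\qquad
\text{if $|y|\le1/\lambda_J$, or if $|a(x)|\le1$.}
\end{equation}

\smallskip\noindent{\bf Part III: conclusion.}
Let $h=g\circ\Sigma$. It is the identity off $W$. The map $\Sigma$ changes
$e^{-|\xi|}$ and $|\sin y|$ by factors between $C_M^{-1}$ and $C_M$, so the
chain rule gives \eqref{adm} for $h$. The map $f=T\circ h\circ T^{-1}$ extends
continuously to $\pm\kappa$ and satisfies (i). By \eqref{Tprime} and
\eqref{adm}, it is $C_M$-bilipschitz, and
\[
d\,|D^2f|\le C_M,\qquad |\dbar f|+d\,|\nabla\dbar f|\le C_M\theta(d).
\]
Now (ii) follows from \eqref{Af}, if $\ve$ is small.

Let $w=T(z)$ be very close to $\Gamma$. Then either $z$ is very close to $\R$
or $|\xi|$ is very large, so \eqref{gain3} applies at $\Sigma(z)$. By
\eqref{bS}, $a(\re\Sigma(z))=b(\xi)+O(\ve)$. The value of $\xi$ at $h(z)$ is
$\xi+S(\xi)+O(\ve)$, so $|T'(h(z))|\approx e^{|S(\xi)|}|T'(z)|$. Altogether,
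\[
|Df(w)v|\approx e^{b(\xi)^2+|S(\xi)|}\,|v|=s\,|v| .
\]
We get (iii) by integrating this estimate along segments, for $f$ near
$\Gamma$ and for $f^{-1}$ near $f(\Gamma)$.
\end{proof}

The property that we want to propagate is the following. We say that a
function $G$ has \emph{unit slope} along a closed set $F$, up to the scale
$\rho$, when
\begin{equation}\label{slope}
\begin{aligned}
G(w)&\le C_2\dist(w,F) &&\text{if }\dist(w,F)\le\rho,\\
\max_{\ol B(w,t)}G&\ge t/C_2 &&\text{if $w\in F$ and $t\le\rho$.}
\end{aligned}
\end{equation}
Here $C_2\ge1$ is the absolute constant of the next lemma.

\begin{lemma}\label{lreset}
Let $u$ be as in Lemma \ref{lspiral}, with $s=u(1)\in[1,M]$, and let $f$ be
given by Proposition \ref{pdef} for this $s$. Then
$C_M^{-1}d_f\le u\circ f^{-1}\le C_Md_f$ on $\ol B(0,1)$. In addition,
$u\circ f^{-1}$ satisfies \eqref{slope} with $F=f(\Gamma)$, some $\rho>0$, and
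an absolute constant $C_2$.
\end{lemma}

\begin{proof}
We have $u\approx s\,d$ on $\ol B(0,1)$ and $f$ is bilipschitz; this gives the
first statement. Near $\Gamma$, (iii) gives $d_f\circ f\approx s\,d\approx u$
with absolute constants, hence the first line of \eqref{slope}. If
$w\in\Gamma$ and $t$ is small, then $B(f(w),t)$ contains the image of
$B(w,t/(C_1s))$. By Lemma \ref{lspiral}(i), the latter ball contains a point
where $d\ge ct/s$, and at that point $u\ge c't$.
\end{proof}

\section{The construction in the plane}\label{S5}

In this section all the objects are invariant under $w\mapsto w+1$.

\begin{definition}
A \emph{configuration} is a triple $(F,A,G)$ with the following properties.
The set $F$ is closed and nonempty. Both $F$ and the set where $A\ne I$ lie in
$\{|\im w|<1/2\}$. The function $G\ge0$ is continuous, it is a solution for
$A$ off $F$, and $G-|\im w|$ is bounded. Finally \eqref{slope} holds for some
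$\rho>0$.
\end{definition}

Let us describe how we break $F$ into pieces. Let $R\ge12$, and let
$0<\ell\le\min(1,\rho)/(10C_2^2)$. Choose a maximal periodic $\ell$-separated
subset $\{c_\alpha\}$ of $F$, and set
\[
r=\ell/R,\qquad D_\alpha=B(c_\alpha,r),\qquad
\Gamma_\alpha=c_\alpha+r\Gamma .
\]
Let $\varphi$ be a smooth cutoff such that $0\le\varphi\le1$,
$|\nabla\varphi|\le C/\ell$, $\varphi=0$ where $\dist(\cdot,F)\le\ell$, and
$\varphi=1$ where $\dist(\cdot,F)\ge2\ell$. Set
\[
\wt A=I+\varphi\,(A-I).
\]
Let $\wt G$ be the solution for $\wt A$ off $\bigcup\Gamma_\alpha$ that
vanishes on these arcs and is such that $\wt G-|\im w|$ is bounded.

To see that $\wt G$ exists, take a smooth function of $\im w$ that vanishes
for $|\im w|\le1$ and equals $|\im w|$ for $|\im w|\ge2$. Correct it by a
function of finite energy on $\C/\Z$, with the Lax--Milgram theorem. The
correction is harmonic with finite energy near the two ends, hence bounded.
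The function $\wt G$ is continuous because the $\Gamma_\alpha$ are continua,
and it is nonnegative by the maximum principle.

\begin{lemma}\label{lperf}
There are absolute constants $R$, $M$ and $C$ such that
\[
|\wt G-G|\le C\ell\ \text{ on }\C,\qquad\text{and}\qquad
s_\alpha:=\wt G(c_\alpha+r)/r\in[1,M]\ \text{ for all }\alpha .
\]
\end{lemma}

\begin{proof}
Let $N=\{\dist(\cdot,F)\le2\ell\}$. Off $N$ the two matrices coincide, and
$\wt G-G$ is a bounded solution. On $N$ we have $G\le2C_2\ell$ and
$\wt G\ge0$. By the maximum principle,
\[
\wt G\ge G-2C_2\ell\quad\text{on }\C .
\]
Fix $\alpha$. By \eqref{slope} there is $w\in\ol B(c_\alpha,3C_2^2\ell)$ such
that $G(w)\ge3C_2\ell$. Then $\dist(w,F)\ge3\ell$ and $\wt G(w)\ge\ell$. Join
$w$ to the circle $\partial B(c_\alpha,\ell/3)$ by a segment, with detours
along the disjoint circles $\partial B(c_\beta,\ell/3)$. This path and the
circle have length at most $C\ell$, and they stay at distance at least
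$\ell/4$ from the arcs. Harnack's inequality gives $\wt G\ge c\ell$ on the
circle, where $c$ does not depend on $R$. Since $\wt G$ is harmonic in
$B(c_\alpha,\ell/3)\sm\Gamma_\alpha$, Lemma \ref{lspiral} yields
$s_\alpha\ge cR/\log R$. We fix $R$ so that this is at least $1$.

Now let $m=\sup(\wt G-G)_+<\infty$. By the maximum principle,
$m\le\sup_N\wt G$. For $w\in N$, the ball $B(w,4\ell)$ contains one of the
arcs $\Gamma_\beta$. So \eqref{decay} and \eqref{slope} give
\[
\wt G(w)\le\tau\sup_{B(w,8\ell)}\wt G\le\tau\,(m+10C_2\ell),
\]
where $\tau<1$ depends only on $R$. Hence $m\le C\ell$, and
$s_\alpha\le(m+C_2r)/r\le M$ for an absolute constant $M\ge2$.
\end{proof}

Notice the order in which the constants were chosen: first $C_1$ and $C_2$,
then $R$ and $M$, and finally $\ve_M$ and $C_M$. From now on all of them are
absolute. Let us assume for the moment that $\theta\le\ve_M$.

We now restore the unit slope. For each $\alpha$, let $f_\alpha$ be given by
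Proposition \ref{pdef}, with $s=s_\alpha$ and the modulus
$t\mapsto\theta(rt)$, which still satisfies \eqref{nd}. Let
$\Phi(w)=c_\alpha+rf_\alpha((w-c_\alpha)/r)$ on $D_\alpha$, and $\Phi(w)=w$
off these disks. Define
\[
F'=\Phi\Big(\bigcup_\alpha\Gamma_\alpha\Big),\qquad G'=\wt G\circ\Phi^{-1},
\qquad
A'=\begin{cases}A_\Phi&\text{on the }D_\alpha,\\ \wt A&\text{elsewhere.}
\end{cases}
\]
Recall that $\wt A=I$ on $B(c_\alpha,\ell)$. So $G'$ is a solution for $A'$
off $F'$, and Lemma \ref{lreset} applies to $u(w)=\wt G(c_\alpha+rw)/r$. There
are finitely many disks in a period, so $G'$ satisfies \eqref{slope} along
$F'$ for some $\rho'>0$, \emph{with the same constant} $C_2$. We may therefore
repeat the operation.

Start from $(F_0,A_0,G_0)=(\R,I,|\im w|)$. Obtain
$(F_{k+1},A_{k+1},G_{k+1})$ from $(F_k,A_k,G_k)$ as above, with a spacing
$\ell_k$ and $r_k=\ell_k/R$. In addition to the constraint on $\ell_k$ that we
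already have, we require that $\ell_{k+1}\le c_0r_k$, where $c_0\le1/100$ is
an absolute constant to be chosen soon. Let $U_k$ be the union of the disks
$D_\alpha$ used at step $k$, let $U_{-1}=\C$, and set
$\delta_k=\dist(\cdot,F_k)$. Since $F_{k+1}\subset\bigcup\frac14\ol{D_\alpha}$,
the $2\ell_{k+1}$-neighborhood of $F_{k+1}$, which contains $\ol{U_{k+1}}$,
lies in $\bigcup\frac12D_\alpha$. In particular all the modifications take
place in $U_0$, and each triple is a configuration. By Lemma \ref{lreset} and
Proposition \ref{pdef},
\begin{equation}\label{stagek}
G_k\approx\delta_k\quad\text{and}\quad
|A_k-I|+\delta_k|\nabla A_k|\le C\theta(\delta_k)
\quad\text{on }\ol{U_{k-1}}\sm F_k .
\end{equation}

Set $E=\bigcap_k\ol{U_k}$. Each disk of $U_k$ meets $E$, and $E$ only meets
its concentric half. Therefore
\begin{equation}\label{dd}
|\delta-\delta_k|\le2\ell_k\ \text{ on }\C,\qquad
\delta\ge r_k/2\ \text{ and }\ \delta\approx\delta_k+\ell_k\ \text{ off }U_k .
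\end{equation}
Off $U_k$ the matrices $A_j$, $j>k$, coincide. We call $A$ their common value,
and set $A=I$ on $E$. Next, $|G_{k+1}-G_k|\le C\ell_k$. This is Lemma
\ref{lperf} off $U_k$, and on $U_k$ both functions are at most $C\ell_k$. So
the $G_k$ converge uniformly to a function $G$, and
\begin{equation}\label{GG}
|G-G_k|\le C\ell_k .
\end{equation}
Near any point of $\Omega=\C\sm E$, the $G_k$ are solutions for $A$ when $k$
is large. Hence $G$ is a solution in $\Omega$.

\begin{proposition}\label{pplane}
We have $G\approx\delta$ on $\C$. The matrix $A$ is smooth in $\Omega$, equal
to $I$ off $U_0$, and satisfies $|A-I|+\delta|\nabla A|\le C\theta(\delta)$ in
$\Omega$ and $|A(w)-A(w')|\le C\theta(|w-w'|)$ on $\C$.
\end{proposition}

\begin{proof}
Each $w\in\Omega$ lies in $U_{k-1}\sm U_k$ for some $k\ge0$. By
\eqref{stagek}--\eqref{GG}, $G(w)\le C(\delta_k(w)+\ell_k)\le C\delta(w)$. The
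same estimates give $G(w)\ge c\delta(w)$ when $\delta_k(w)\ge C_3\ell_k$, for
a large absolute constant $C_3$.

Suppose that $\delta_k(w)<C_3\ell_k$, so that $\delta(w)\approx\ell_k$. On the
circles that bound $U_k$ we have $G_{k+1}\ge cr_k$, by \eqref{stagek}. If
$c_0$ is small enough, \eqref{GG} gives $G\ge cr_k/2$ on these circles. We can
join $w$ to one of them by a path of length at most $C\ell_k$ that avoids
$U_k$. On this path $\delta\ge r_k/2$, so $G(w)\ge c\ell_k$ by Harnack's
inequality. Thus $G\approx\delta$ in $\Omega$. Also $G=0$ on $E$, by
\eqref{stagek}--\eqref{GG}.

On $U_{k-1}\sm U_k$ we have $A=I+\varphi_k(A_k-I)$, where $\varphi_k$ is the
cutoff of step $k$. This is a smooth matrix, equal to $I$ near all the circles
that bound this region. Where $\varphi_k\ne0$, we have $\delta\approx\delta_k$
and $|\nabla\varphi_k|\le C/\delta_k$. So
$|A-I|+\delta|\nabla A|\le C\theta(\delta)$ follows from \eqref{stagek}.

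Finally let $t=|w-w'|$. If $t\ge\delta(w)/2$, then
$|A(w)-A(w')|\le C\theta(3t)\le3C\theta(t)$. Otherwise
$|A(w)-A(w')|\le Ct\,\theta(\delta(w))/\delta(w)\le C\theta(t)$.
\end{proof}

For a general modulus $\theta$, we run the construction with
$c\min(\theta,1)$, where $c$ is a small absolute constant. In $\R^n$ we
replace $E$, $A$ and $G$ with
\begin{equation}\label{prod}
E\times\R^{n-2},\qquad
\begin{pmatrix}A(w)&0\\0&I\end{pmatrix},\qquad G(w,t)=G(w).
\end{equation}
This proves (b) in Theorem \ref{tmain}. It also proves (c): since
$|\nabla A|\le C/\delta$, the interior gradient estimate gives
$|\nabla G|\le CG/\delta\le C$.

\section{Geometry and elliptic measure}\label{S6}

The next two lemmas use only \eqref{Gd}. In both of them $E\subset\R^n$ is any
nonempty closed set with empty interior, $A$ is any symmetric elliptic matrix,
and $G$ is a solution in $\Omega$ that satisfies \eqref{Gd}.

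\begin{lemma}\label{lAR}
Each $X\in\Omega$ is the origin of an unbounded path along which $C\delta$ is
at least the length travelled. The set $\Omega$ has corkscrew points, and $E$
is Ahlfors regular.
\end{lemma}

\begin{proof}
Let $Y$ be the point of a shortest segment from $X$ to $E$ where
$\delta(Y)=\eta\delta(X)$. If $\eta$ is small, $G(Y)\le G(X)/2$. Let $m$ be
the maximum of $G$ on $\ol B(X,(1-\eta/2)\delta(X))$, attained at $X_1$.
Harnack's inequality for $m-G$ gives
\[
m-G(X)\ge c\,(m-G(Y))\ge c\,G(X)/2 .
\]
We repeat this from $X_1$, and so on. The values $G(X_j)$ grow at least
geometrically, and $|X_{j+1}-X_j|\le CG(X_j)$. On the segment
$[X_j,X_{j+1}]$ we have $\delta\ge cG(X_j)$. So the polygonal path through the
$X_j$ has the required property. To find a corkscrew point in $B(x,r)$, start
very close to $x$ and travel a length $r/2$.

The function $G$ is a subsolution on $\R^n$, so $\mu=\dv A\nabla G$ is a
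positive measure carried by $E$. Let $B=B(x,r)$ with $x\in E$. Caccioppoli's
inequality gives $\mu(B)\le Cr^{n-1}$. For the lower bound, let $h\ge G$ be
the solution in $B$ with the boundary values of $G$, and set $v=h-G\le Cr$. We
have $h\ge cr$ at a corkscrew point of $\frac12B$, hence on all of $\frac12B$.
By \eqref{Gd}, $v\ge cr/2$ on a ball $B(x,c'r)$. Poincar\'e's inequality now
gives
\[
c''r^n\le\int_BA\nabla v\cdot\nabla v=\int_Bv\,d\mu\le Cr\,\mu(B).
\]
So $\mu(B)\approx r^{n-1}$ for all these balls. It follows that
$\mu\approx\sigma$ and that $E$ is Ahlfors regular.
\end{proof}

\begin{lemma}\label{lLip}
Let $y\in E$. Let $0\le u\le1$ be continuous in $B(y,2r)$, zero on $E$, and a
solution off $E$. Then $u\le C\delta/r$ on $B(y,r)$.
\end{lemma}

\begin{proof}
Take $r=1$, and set $B_j=B(y,1+2^{-j})$ and $t_j=4^{-j}\eta$, with $\eta$
small. We prove by induction that
\[
u\le\lambda_jG+8^{-j}\ \text{ on }B_j,\qquad\text{where }\ \lambda_0=0,\quad
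\lambda_{j+1}=\lambda_j+C\,8^{-j}/t_j ,
\]
and $C$ is the constant in \eqref{Gd}. If this holds for $j$, then
$v=(u-\lambda_{j+1}G)_+$ is a subsolution in $B_j$. It is at most $8^{-j}$,
and it vanishes where $\delta\ge t_j$. By the corkscrew condition, every ball
of radius $C't_j$ contains a ball of radius $t_j$ on which $\delta\ge t_j$. So
\eqref{decay} divides the bound on $v$ by a fixed factor each time we reduce
the radius by $2C't_j$. Between $B_j$ and $B_{j+1}$ this can be done
$\lfloor1/(4C'\eta)\rfloor$ times. If $\eta$ is small, we get
$v\le8^{-j-1}$ on $B_{j+1}$, which is the estimate for $j+1$. The $\lambda_j$
are bounded, and the lemma follows.
\end{proof}

Assume in addition that $n\ge3$, and let $y\in E$ and
$X\in\Omega\sm B(y,20r)$. We apply Lemma \ref{lLip} to $G^X$ in $B(y,8r)$.
Then we apply \eqref{cacc} to small balls centered on $E\cap B(y,3r)$, and use
a covering argument. The result is
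\begin{equation}\label{kernel}
\omega^X(F)\le C\,r^{-1}\sigma(F)\sup_{B(y,8r)}G^X
\qquad\text{for Borel sets }F\subset E\cap B(y,3r).
\end{equation}

We return to the set of Section \ref{S5}. By Lemma \ref{lAR} it is Ahlfors
regular, and $\Omega$ has corkscrew points. In the plane, $\Omega$ is the
increasing union of the connected sets $\C\sm\ol{U_k}$, so it is connected.
The same is then true for the product \eqref{prod}.

\begin{lemma}
The set $E$ is purely unrectifiable.
\end{lemma}

\begin{proof}
In the plane, the centers of the disks of $U_k$ are $\ell_k$-separated, and
their radius is at most $\ell_k/12$. So for $w\in E$ and all $k$, the set $E$
misses the annulus $\{w':\ell_k/6<|w'-w|<\ell_k/2\}$. Thus in $\R^n$, the
rescalings of $\sigma$ at any point of $E$, at the scales $\ell_k$, give no
mass to the open set $\{1/6<|w|<1/2\}\times\R^{n-2}$. Every hyperplane through
the origin meets this set. But at almost every point of a rectifiable subset
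of $E$, the rescalings of $\sigma$ converge weakly to the surface measure on
such a hyperplane \cite[Chapters 6 and 16]{Ma}. So rectifiable subsets of $E$
have measure zero.
\end{proof}

\begin{lemma}\label{lsu}
The set $\Omega$ is semi-uniform.
\end{lemma}

\begin{proof}
We start in the plane. If $F$ is a line or a segment, every point is joined to
every point of $F$ by a cigar for $F$. If $F$ is a segment, every point is
also the origin of an unbounded path along which $C\dist(\cdot,F)$ is at least
the length travelled. By Lemma \ref{lspiral}(i) and Proposition \ref{pdef},
the same holds for each arc of $F_k$, with absolute constants.

Let $D$ be a disk of $U_{k-1}$, or $D=\C$ if $k=0$, and set
$V(D)=\ol D\sm U_k$. On $V(D)$ we have $\delta\approx\delta_k+\ell_k$, by
\eqref{dd}. Take one of the paths above for $F_k\cap D$, starting in $V(D)$.
Project radially on $\partial D$ the parts that leave $\ol D$. Then replace
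each passage through a disk of $U_k$ by the shorter arc of its boundary. These
operations multiply lengths by at most $\pi/2$, and they produce two kinds of
paths in $V(D)$.
\begin{itemize}
\item If $D\ne\C$, any $w\in V(D)$ is joined to $\partial D$ by a path along
which $C\delta$ is at least the length travelled.
\item Any $w\in V(D)$ is joined to the boundary of any disk
$B(c_\beta,r_k)\subset D$ of $U_k$ by a path of length at most $C|w-c_\beta|$,
along which $C\delta$ is at least the length to the nearer end.
\end{itemize}
If $w\in\partial D$ in the second case, then $\delta(w)$ is comparable to the
radius of $D$. So $C\delta$ is at least the remaining length all along the
path.

Let $X\in\Omega$ and $y\in E$ be given. Let $D$ be the smallest of our disks
that contains both points, or $\C$ if there is none. We go from $X$ to $V(D)$
by paths of the first kind. Then we use paths of the second kind to descend to
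$y$ through the nested disks that contain $y$. A disk that contains only one
of $X$ and $y$ has radius at most $2|X-y|$. The radii decrease geometrically,
so the total length is at most $C|X-y|$. On each piece that lies in some
$V(D')$, the pieces in the smaller disks add only $C\ell_j\le C'\delta$ to the
length to an end, where $\ell_j$ is the spacing used in $D'$. So the whole
path is a cigar.

In $\R^n$, let $X=(w,t)$ and $y=(w',t')$. From $w$, follow the planar path of
Lemma \ref{lAR} for a length $|X-y|$. Then move from $t$ to $t'$ along a
segment, and finish with a planar cigar to $w'$.
\end{proof}

This completes the proof of (a), and only (d) remains.

\begin{proof}[Proof of {\rm(d)} in Theorem \ref{tmain}]
Assume first that $n\ge3$. Let $y\in E$ and $X\in\Omega\sm B(y,20r)$, and set
$m=\omega^X(B(y,r))$. For $Y\in\Omega\cap B(y,10r)$, follow a cigar from $Y$
to $y$ until the remaining length is $cr$. This gives a Harnack chain of
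length at most $C\log(2+r/\delta(Y))$. By \eqref{bour},
\[
\omega^Y(B(y,r))\ge c\,(\delta(Y)/r)^{\beta}
\]
for some $\beta>0$. On $\partial B(Y,\delta(Y)/2)$ we have
$G^Y\le C\delta(Y)^{2-n}$. By Harnack's inequality and the maximum principle
outside of this ball,
\[
G^X(Y)=G^Y(X)\le C\delta(Y)^{2-n}\frac m{\omega^Y(B(y,r))}
\le C\,m\,r^{2-n}\Big(\frac r{\delta(Y)}\Big)^{\beta+n-2}.
\]
Since $E$ is Ahlfors regular, $(r/\delta)^{1/2}$ has a bounded average on
$B(y,10r)$. The function $G^X$ is a subsolution in this ball. Moser's local
bound, with the exponent $1/(2(\beta+n-2))$, gives
$G^X\le Cm\,r^{2-n}$ on $B(y,8r)$. With \eqref{kernel}, this proves
\eqref{RH}, even for $F\subset B(y,3r)$.

When $n=2$, we use the product in $\R^3$. By the uniqueness of bounded
solutions, $\omega^X(F)=\omega^{(X,0)}(F\times\R)$. Cut $\R$ into intervals
$I_i$ of length $r$ and centers $t_i$. Then
$F\times I_i\subset B((y,t_i),3r)$, and we may apply the previous estimate to
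these sets. The balls $B((y,t_i),r)$ lie in $B(y,r)\times\R$ and have bounded
overlap, so we get \eqref{RH} by summing over $i$.

It follows from \eqref{RH} that $\omega^X\ll\sigma$. Conversely, let
$\sigma(F)>0$, and let $y$ be a density point of $F$. For $r$ small,
\eqref{RH} gives $\omega^X(B(y,r)\sm F)\le\frac12\omega^X(B(y,r))$. The
right-hand side is positive, by \eqref{bour} and because $\Omega$ is
connected. Hence $\omega^X(F)>0$. Theorem \ref{tmain} follows.
\end{proof}

\section{What compactness gives without Harnack chains}\label{S7}

We now prove Theorem \ref{tflat}, along the lines of \cite[Section 7]{DM1}. We
use the following theorem of Hofmann, Le, Martell and Nystr\"om \cite{HLMN}.
Let $E\subset\R^n$, $n\ge3$, be Ahlfors regular. Assume that harmonic measure
on $\R^n\sm E$ satisfies
\begin{equation}\label{weakA}
\omega^X(F)\le C\big(\sigma(F)/\sigma(B)\big)^\gamma\omega^X(2B)
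\end{equation}
for some $\gamma>0$, all balls $B$ centered on $E$, all $F\subset E\cap B$,
and all $X\notin4B$. Then $E$ is uniformly rectifiable, with constants that
depend only on $n$ and the constants above. By \cite{DS}, this implies that
\eqref{window} holds with $T=\infty$ and all $r$, with a constant that depends
only on the same data and $\ve$.

\begin{proof}[Proof of Theorem \ref{tflat}]
Fix $\ve$ and $T$, and let $x_j\in E$ and $r_j\to0$ be arbitrary. Set
\[
E_j=r_j^{-1}(E-x_j),\qquad A_j(X)=A(x_j+r_jX),\qquad
G_j(X)=r_j^{-1}G(x_j+r_jX).
\]
It is enough to show that, along a subsequence, \eqref{window} holds for $E_j$
in the unit ball, with a constant that does not depend on $T$ or on the
sequence.

The $G_j$ are locally equicontinuous, by \eqref{Gd} and the interior H\"older
estimate. After extraction, $E_j$ converges locally in Hausdorff distance to a
set $E_\infty$, and $G_j$ converges locally uniformly to a function
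$G_\infty$. By uniform continuity we may also assume that $A_j$ converges
locally uniformly to a constant matrix $A_\infty$. By Caccioppoli's
inequality, $\nabla G_j$ converges weakly in $L^2_{loc}$, so $G_\infty$ is a
solution for $A_\infty$ off $E_\infty$. The estimate \eqref{Gd} and the
corkscrew condition pass to the limit. By Lemma \ref{lAR}, $E_\infty$ is
Ahlfors regular.

After a linear change of variables, $G_\infty$ is harmonic. Then
\eqref{kernel} and \eqref{cfms}, applied to a covering of $B$ by a bounded
number of smaller balls, give \eqref{weakA} with $\gamma=1$. So $E_\infty$ is
uniformly rectifiable. Its constants depend only on $n$, the ellipticity, and
the constant in \eqref{Gd}.

We use the subscripts $j$ and $\infty$ for the objects associated to $E_j$ and
$E_\infty$. Let $j$ be large, $t\in[1/T,1]$, and $y\in E_j\cap B(0,1)$. Then
$E_j$ and $E_\infty$ lie within $\ve t/10$ of each other in $B(0,10)$. If
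$(y,t)\in\cB_j(\ve)$, it follows that $(y',2t)\in\cB_\infty(\ve/10)$ for all
$y'\in E_\infty\cap B(y,t/2)$. Indeed, a good hyperplane for $(y',2t)$ would
also be good for $(y,t)$. By Vitali's covering lemma and the Ahlfors
regularity of the two sets,
\[
\sigma_j\big(\{y\in B(0,1):(y,t)\in\cB_j(\ve)\}\big)
\le C\,\sigma_\infty\big(\{y'\in B(0,2):(y',2t)\in\cB_\infty(\ve/10)\}\big).
\]
We integrate against $dt/t$ on $[1/T,1]$. The right-hand side gives at most
$C_\ve$, because $E_\infty$ is uniformly rectifiable. This completes the
proof.
\end{proof}

Theorem \ref{tmain} shows that the dependence of $r_T$ on $T$ cannot be
removed. For our set, each range of scales between $\ell_k$ and $\ell_{k-1}$
makes a bounded but definite contribution to the integral in \eqref{window}.
These ranges get longer as $A$ gets closer to a constant, and there are
infinitely many of them.

\end{document}
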